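\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\M{\mathcal{M}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Stability of the Skyrmion on $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Skyrme energy of a map $u:\R^3\to\S^3$ with pion mass $m\ge0$ is
\[
E(u)=\int|\nabla u|^2+\sum_{i<j}|\partial_iu\wedge\partial_ju|^2+m^2|u-e|^2 .
\]
Its basic critical point is the Skyrmion $U$, the hedgehog of degree one. We prove that $U$ is stable under arbitrary perturbations, for every $m\geq0$. Its second variation is nonnegative and vanishes only along translations and rotations. Moreover, all maps $u$ near $U$ satisfy
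\[
E(u)-E(U)\ge{\bf c}\,\inf_{\phi\in\M}d(u,\phi)^2,
\]
where $\M$ is the orbit of $U$ and $d$ is the energy distance. The proof uses no numerical information on $U$. We also show that for $m=0$ every hedgehog of higher degree is unstable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $m\ge0$ and $e=(1,0,0,0)\in\S^3\subset\R^4$. Let $X$ be the completion of $C_c^\infty(\R^3;\R^4)$ in the norm $\|v\|_X^2=\int|\nabla v|^2+m^2|v|^2$, so that $X\subset L^6$. Put $\Omega_{ij}(u)=\partial_iu\wedge\partial_ju$ and $|\Omega|^2=\sum_{i<j}|\Omega_{ij}|^2$. The Skyrme energy \cite{Sk,AN} and the associated distance are
\[
E(u)=\|u-e\|_X^2+\|\Omega(u)\|_{L^2}^2,\qquad d(u,\phi)^2=\|u-\phi\|_X^2+\|\Omega(u)-\Omega(\phi)\|_{L^2}^2 .
\]
They are defined on the class $\mathcal A$ of maps $u:\R^3\to\S^3$ with $u-e\in X$ and $\Omega(u)\in L^2$.

Write $r=|x|$ and $\theta=x/r$. A \emph{hedgehog} is a smooth critical point of the form $U=(\cos f(r),\sin f(r)\,\theta)$ with $f(\infty)=0$. The Euler--Lagrange expression of an equivariant map is equivariant, so criticality is equivalent to
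\begin{equation}\label{ode}
\big((r^2+2\sin^2f)f'\big)'=\sin2f\,\Big(1+f'^2+\frac{\sin^2f}{r^2}\Big)+m^2r^2\sin f .
\end{equation}
A \emph{Skyrmion} is a hedgehog with $f(0)=\pi$ and $f'<0$ on $[0,\infty)$. It is Skyrme's model of the nucleon. For $m=0$ it exists and is unique \cite{KL,MT}, and Appendix~\ref{appB} shows that one exists for every $m\ge0$. No closed formula for $f$ is known. Given a Skyrmion $U$, we write
\[
\M=\{R\,U(\cdot-a)\,|\,a\in\R^3,\ R\in{\rm SO}(3)\},
\]
where $R$ acts on the last three components.

For $m=0$, minimizers of degree $\pm1$ exist \cite{Es,LY}, but they are not known to be hedgehogs. Creek, Donninger, Schlag and Snelson \cite{CDSS} proved that the massless Skyrmion is linearly stable within the equivariant class, using an explicit approximation of $f$ with rigorous error bounds. The global regularity theorem of Li \cite{Li} also concerns that class. For general perturbations, stability is supported by numerical computations (see \cite{MK} and \cite[Chapter~9]{MS}) and is assumed throughout the physics literature. To the best of our knowledge the following question has remained open, even at the linear level.

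\medskip
{\it Is the Skyrmion stable, that is, a local minimizer of $E$, when no symmetry is imposed on the perturbation?}
\medskip

We show that it is, with a quantitative estimate.

\begin{theorem}\label{main}
Let $m\ge0$ and let $U$ be a Skyrmion. There are $\delta_0,{\bf c}>0$ such that every $u\in\mathcal A$ with $\|u-U\|_{L^2(B_{1/\delta_0})}<\delta_0$ satisfies
\begin{equation}\label{stab}
E(u)-E(U)\ge{\bf c}\,\inf_{\phi\in\M}d(u,\phi)^2 .
\end{equation}
\end{theorem}

Smooth variations show that the exponent $2$ cannot be lowered. The neighbourhood is large, since no closeness of derivatives is required.

The time-dependent Skyrme equation has the conserved energy
\[
\mathcal E(t)=E(u(t))+\int|\partial_tu|^2+\sum_i|\partial_tu\wedge\partial_iu|^2 .
\]
Theorem~\ref{main} gives orbital stability for as long as a solution exists.

\begin{corollary}\label{orbit}
There is $\eta_0>0$ with the following property. Let $u:[0,t_*)\to\mathcal A$ be a path such that $u-e$ is continuous in $X$ and $\mathcal E(t)\le\mathcal E(0)$ for all $t$. If $\inf_\M\|u(0)-\phi\|_X<\eta_0$ and $\mathcal E(0)-E(U)<{\bf c}\,\eta_0^2$, then
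\[
{\bf c}\inf_{\phi\in\M}d(u(t),\phi)^2+\|\partial_tu(t)\|_{L^2}^2\le\mathcal E(0)-E(U)\qquad\text{for all }t\in[0,t_*).
\]
\end{corollary}

The core of the paper is the linear statement. Call $v\in X$ \emph{tangent} if $\<U,v\>=0$ almost everywhere. Let $S(v)$ be one half of the second variation of $E$ at $U$, see \eqref{defS}.

\begin{theorem}\label{gap}
We have $S(v)\ge0$ for all tangent $v\in X$, with equality exactly on the six-dimensional space $T_U\M$. There is $c_0>0$ such that $S(v)\ge c_0\|v\|_X^2$ for all tangent $v$ that are $X$-orthogonal to $T_U\M$.
\end{theorem}

This contains the equivariant result of \cite{CDSS}, which corresponds to Step~1 in Section~\ref{sec4}.

Our strategy comes from the work of Wang and Zhang \cite{WZ} on the spinorial Sobolev inequality, a stability theorem of Bianchi--Egnell type \cite{BE}. At a Killing spinor, the difficult term of their second variation involves only one scalar component of the perturbation. They observe that this scalar respects the decomposition into spherical harmonics, and they determine sharply how large it can be in each block. The higher blocks are then positive, and the lowest one is bounded below by a square that vanishes along the symmetries. The nonlinear estimate follows by a compactness argument of Figalli and Zhang \cite{FZ}.

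We bring the second variation of $E$ into a form to which this scheme applies. Write $v=-dU(Z)$ and $Z=\alpha\,\theta+\xi$, with $\xi$ tangent to the spheres. After adding a null Lagrangian built from the radial stress of $U$, the difficult term involves only $\dot\alpha=r\partial_r\alpha$ and the scalar $\gamma=\alpha+\frac12\dv\xi$; see Proposition~\ref{second}. In harmonics of degree $\ell\geq2$, the scalar $\gamma$ is controlled through a sharp estimate for $\dv\xi$. In degree $\ell=1$ we obtain an exact sum of squares.

The new difficulty is that $U$, unlike a Killing spinor, is not explicit, and the coefficients of $S$ depend on $r$. It turns out that three inequalities for the singular values $p,q,q$ of $dU$ suffice.

\begin{proposition}\label{profile}
For a Skyrmion put $p=-f'$ and $q=\sin f/r$. Then for all $r>0$
\begin{equation}\label{three}
p>q,\qquad p^2(1+2q^2)>3q^2,\qquad q'<0 .
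\end{equation}
\end{proposition}

Two further ingredients are classical. Null Lagrangians are a standard tool for stability in elasticity, see \cite{Si}. Zero modes are used to treat the lowest angular block in Mironescu's work on the Ginzburg--Landau vortex \cite{Mi}. Here we need a second zero mode besides the translations. For $m=0$ it comes from the rotations of $\S^3$ that move $e$. It does not decay, but it determines the sum of squares, and the resulting formula also works for $m>0$. The same mode gives the following complement, which is expected on numerical grounds \cite{MS}.

\begin{theorem}\label{higher}
Let $m=0$. At every hedgehog with $f(0)=n\pi$, $n\ge2$, the second variation takes negative values.
\end{theorem}

Our results are local, and the constants $\delta_0,{\bf c},c_0$ are not explicit. We do not prove that $U$ is the global minimizer in its degree, and this remains open. For related models on the domain $\S^3$, where the solution is explicit, see \cite{Lo,Ma,WZ2}.

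\medskip
\noindent{\it Plan of the paper.} Section~\ref{sec2} collects the basic identities, and Section~\ref{sec3} proves Proposition~\ref{profile}. Section~\ref{sec4} contains the proofs of Theorem~\ref{gap} and Corollary~\ref{orbit}, and Section~\ref{sec5} that of Theorem~\ref{higher}. Appendix~\ref{appA} derives Theorem~\ref{main} from Theorem~\ref{gap}. Appendix~\ref{appB} constructs a Skyrmion for each $m$.

\section{Preliminaries}\label{sec2}

\subsection{The profile equation}
A dot denotes $r\,\partial_r$. We put
\[
c=\cos f,\quad s=\sin f,\quad k=p/q,\quad h=1+ck,\quad P=p^2,\quad Q=q^2,\quad K=k^2 .
\]
Equation \eqref{ode} gives
\begin{equation}\label{sys}
\dot c=s^2k,\qquad \dot q=-hq,\qquad (1+2Q)\dot p=-2p-2cq(1+Q-P)-m^2r^2q,
\end{equation}
and therefore
\begin{equation}\label{kdot}
(1+2Q)\dot k=k(2Q-1)+c\big(K(1+4Q)-2(1+Q)\big)-m^2r^2 .
\end{equation}
The following abbreviations are used throughout:
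\begin{gather*}
A=P(1+2Q),\qquad g=Q(1+Q),\qquad y=2PQ-2g,\qquad V=(1+Q)(P-Q),\\
\tau=A-2Q-Q^2,\qquad N=3P+2PQ-2Q-3Q^2,\qquad \Pi=2m^2(1-c),\qquad \mu=2m^2r^2pq .
\end{gather*}
Here $\Pi=m^2|U-e|^2$ is the potential energy density, and $\tau-\Pi$ is the radial stress. By \eqref{sys}, $\dot\tau=-4P-2y-\mu$. Hence
\begin{equation}\label{stress}
(r\tau)'=\tau+\dot\tau=-N-\mu,\qquad \dot\Pi=-\mu .
\end{equation}

\begin{lemma}\label{decay}
For a Skyrmion, $k>7/4$ for large $r$, and $|\nabla^j(U-e)|=O(r^{-7/4-j})$ for $j=0,1,2$.
\end{lemma}

\begin{proof}
As $r\to\infty$ we have $c\to1$ and $Q\to0$. For $0<k\le7/4$ the right side of \eqref{kdot} is at most $K-k-2+o(1)\le-\frac{11}{16}+o(1)$. If $k\le7/4$ at a large radius, then $k$ would later become negative, which is impossible. So $k>7/4$ eventually. If $m>0$, the same argument applies with any number in place of $7/4$.

Since $r(\log\tan\frac f2)'=-k$, we get $(1+m^2r^2)f=O(r^{-7/4})$ in both cases. By \eqref{ode}, the positive function $(r^2+2s^2)p$ is eventually decreasing, so $p$ is bounded. The limit of this function is $0$, since otherwise $f\geq{\rm const}/r$. Integrating \eqref{ode} from $r$ to $\infty$ gives $p=O(r^{-11/4})$, and then \eqref{ode} gives $f''=O(r^{-15/4})$.
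\end{proof}

In particular $U-e\in H^2$, and $(a,R)\mapsto RU(\cdot-a)-e$ is of class $C^1$ with values in $X$. The space $T_U\M$ consists of the fields $dU(Z)$, where $Z$ is a Killing field of $\R^3$.

\subsection{Expansion of the energy}
Let $(Lv)_{ij}=\partial_iU\wedge\partial_jv+\partial_iv\wedge\partial_jU$, so that $\Omega(U+v)=\Omega(U)+Lv+\Omega(v)$. With $W=|\nabla U|^2+2|\Omega(U)|^2+m^2(1-c)$ we define, for $v\in X$,
\begin{equation}\label{defS}
B(v)=\int2\<\Omega(U),\Omega(v)\>-W|v|^2,\qquad S(v)=\|v\|_X^2+\|Lv\|_{L^2}^2+B(v).
\end{equation}

\begin{lemma}\label{expand}
The quadratic form $B$ is bounded and sequentially weakly continuous on $X$. For all $u\in\mathcal A$,
\begin{equation}\label{exact}
E(u)-E(U)=d(u,U)^2+B(u-U).
\end{equation}
\end{lemma}

\begin{proof}
By the antisymmetry of $\Omega_{ij}$, an integration by parts gives
\[
2\int\<\Omega(U),\Omega(v)\>=-\sum_{i,j}\int\<\partial_i\Omega_{ij}(U),v\wedge\partial_jv\> .
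\]
Lemma~\ref{decay} shows that $\nabla\Omega(U)$ and $W^{1/2}$ lie in $L^3$. Multiplication by an $L^3$ function is compact from $X$ to $L^2$, and the first claim follows.

Next we claim that
\[
\<U-e,v\>_X+\int\<\Omega(U),Lv\>=\int W\<U,v\>\qquad\text{for all }v\in X .
\]
For tangent $v\in C_c^\infty$ this is the Euler--Lagrange equation. For $v=\varphi U$ with $\varphi\in C_c^\infty$ it follows from $\<U,\partial_iU\>=0$. The general case follows by density, as $W\in L^{6/5}$.

Now let $v=u-U$, so that $2\<U,v\>=-|v|^2$. Expanding the two squares in $E(u)$ gives \eqref{exact}.
\end{proof}

If $u_\varepsilon$ is a smooth compactly supported variation of $U$ with initial velocity $v$, then \eqref{exact} gives $E(u_\varepsilon)=E(U)+\varepsilon^2S(v)+O(\varepsilon^3)$. Applying \eqref{exact} along curves in $\M$ shows that $S=0$ on $T_U\M$.

\subsection{Vector fields on $\S^2$}
For a $2\times2$ matrix $T$, let $T^\circ$ be its symmetric trace-free part. Then $|T|^2=2|T^\circ|^2+2\det T$. For a vector field $\xi$ on $\S^2$, the Bochner formula gives
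\begin{equation}\label{bochner}
2\int_{\S^2}\det\nabla\xi=\int_{\S^2}|\xi|^2,\qquad
2\int_{\S^2}|(\nabla\xi)^\circ|^2=\int_{\S^2}(\dv\xi)^2+(\curl\xi)^2-2|\xi|^2 .
\end{equation}
Let $Y$ run through a real orthonormal basis of spherical harmonics, with $-\Delta Y=\Lambda Y$ and $\Lambda=\ell(\ell+1)$. Every $\xi$ can be written as $\sum_{\ell\ge1}\beta_Y\nabla Y+\xi^\perp$ with $\dv\xi^\perp=0$. By \eqref{bochner} this decomposition is orthogonal for $\int|(\nabla\xi)^\circ|^2$. For $\xi=\beta\nabla Y$ we have
\begin{equation}\label{korn}
2\int_{\S^2}|(\nabla\xi)^\circ|^2=\frac{\Lambda-2}{\Lambda}\int_{\S^2}(\dv\xi)^2 .
\end{equation}
The factor vanishes for $\ell=1$ and is at least $2/3$ for $\ell\ge2$. This is our counterpart of the sharp estimates for eigenspinors in \cite{WZ}.

\section{Estimates for the profile}\label{sec3}

We prove a slightly more general statement, which is also needed in Appendix~\ref{appB}. Together with Lemma~\ref{decay} it yields Proposition~\ref{profile}.

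\begin{proposition}\label{general}
Let $f\in C^\infty([0,r_*))$, $r_*\le\infty$, solve \eqref{ode} with $f(0)=\pi$, $f>0$ and $f'<0$ on $[0,r_*)$. Assume $\limsup_{r\to r_*}k>\sqrt3$. Then on $(0,r_*)$
\[
k>1,\qquad \kappa:=K(1+2Q)>3,\qquad h>0 .
\]
\end{proposition}

\begin{proof}
Note that $k\to1$ as $r\to0$.

\emph{Step 1: $k>1$.} Put $b=Q(2Q-1)/(1-c)$. Since $r^2Q=1-c^2$, the right side of \eqref{kdot}, evaluated at $k=1$, equals $r^2(b-m^2)$. Moreover
\[
(1-c)\dot b=Q\big[(2Q-1)(1+c)k-2(4Q-1)h\big].
\]
If $k\le1$, then $h\ge(1+c)k>0$. Hence
\begin{equation}\label{bdot}
\dot b<0\quad\text{wherever } k\le1\text{ and } b\ge0 .
\end{equation}
At a point with $k=1$ and $\dot k=0$ we have $b=m^2$, and so $(1+2Q)\ddot k=r^2\dot b<0$. Thus, if $k\le1$ somewhere, then $k<1$ somewhere.

Let $(r_1,r_2)$ be a maximal interval on which $k<1$. By assumption $r_2<r_*$. Then $k(r_2)=1$ and $\dot k(r_2)\ge0$, which means $b(r_2)\ge m^2$. By \eqref{bdot}, $b$ is decreasing and larger than $m^2$ on $(r_1,r_2)$.

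If $r_1>0$, then $k(r_1)=1$ and $\dot k(r_1)>0$, a contradiction. Suppose $r_1=0$. For small $r$ we have $c<0$, so the right side of \eqref{kdot} is a concave function of $k$. It is positive at $k=1$ and, for small $r$, also at $k=0$. Therefore $\dot k>0$ near $r=0$. This contradicts $k<1=k(0)$.

\emph{Step 2: $\kappa>3$.} From \eqref{sys},
\[
\dot\kappa=-2K+2ck(\kappa-2-2Q)-2m^2r^2k .
\]
Where $\kappa\le3$, Step~1 gives $1+2Q<\kappa\le3$, so $|\kappa-2-2Q|<1<k$ and $\dot\kappa<0$. Hence $\kappa\le3$ at one point implies $K\le\kappa\le3$ at all later points. This contradicts the assumption on $k$.

\emph{Step 3: $h>0$.} We may write \eqref{kdot} as
\[
(1+2Q)k\dot k=-2(1+Q)(K-1)+h\big(\kappa-2+2Q(K-1)\big)-m^2r^2k .
\]
Where $h\le0$ we have $c<0$ and, by Steps 1 and 2, $\dot k<0$. There $\dot h=s^2K+c\dot k>0$. So $h(r_0)\le0$ implies $h<0$ and $\dot k<0$ on $(0,r_0)$. This contradicts $k>1=k(0)$.
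\end{proof}

\section{Stability of the Skyrmion}\label{sec4}

Since $p,q>0$, every tangent field can be written as $v=-dU(Z)$. We decompose $Z=\alpha\,\theta+\xi$, where $\alpha(r,\cdot)$ is a function and $\xi(r,\cdot)$ is a vector field on the unit sphere $\S^2$. When applied to $\alpha$ and $\xi$, the symbols $\nabla$ and $\dv$ refer to $\S^2$.

\begin{proposition}\label{second}
Let $Z\in C_c^\infty(\R^3\setminus\{0\};\R^3)$ and $\gamma=\alpha+\frac12\dv\xi$. Then
\begin{multline}\label{formula}
S(v)=\int_0^\infty\!\!\int_{\S^2}\Big\{A\dot\alpha^2+2y\,\dot\alpha\gamma+4Q^2\gamma^2+g\,|\dot\xi-\xi+\nabla\alpha|^2\\
+2Q(1+P)\,|(\nabla\xi)^\circ|^2+V\big(|\nabla\alpha|^2-2\alpha^2\big)\Big\}\,d\theta\,dr .
\end{multline}
\end{proposition}

\begin{proof}
Take an orthonormal frame $e_1=\theta,e_2,e_3$ and put $G_{ij}=\<D_{e_j}Z,e_i\>$ and $F=I+\varepsilon G$. Let $(\lambda_1,\lambda_2,\lambda_3)=(P,Q,Q)$ and $(\nu_1,\nu_2,\nu_3)=(Q^2,PQ,PQ)$. The variation $u_\varepsilon=U\circ({\rm id}+\varepsilon Z)^{-1}$ has velocity $v$, and a change of variables gives
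\[
E(u_\varepsilon)=\int\det F\,\Big(\sum_i\lambda_i|F^{-T}e_i|^2+\Pi\Big)+\frac1{\det F}\sum_j\nu_j|Fe_j|^2 .
\]
Put $\Delta_{ij}=G_{ii}G_{jj}-G_{ij}G_{ji}$ and $\sigma=\Delta_{12}+\Delta_{13}+\Delta_{23}$. The coefficients of $\varepsilon^2$ in $\det F$, $\det F\,|F^{-T}e_i|^2$ and $|Fe_j|^2/\det F$ are, respectively,
\[
\sigma,\qquad\sum_jG_{ij}^2-2\sum_{j\ne i}\Delta_{ij}+\sigma,\qquad\sum_{i\ne j}G_{ij}^2+(\tr G-G_{jj})^2-\sigma .
\]
Hence $S(v)$ is the integral over $\R^3$ of
\begin{multline*}
\sum_{i,j}\lambda_iG_{ij}^2+\sum_j\nu_j\Big(\sum_{i\ne j}G_{ij}^2+(\tr G-G_{jj})^2\Big)\\
+(\Pi-A-Q^2)(\Delta_{12}+\Delta_{13})+(\Pi+P-2Q-2PQ-Q^2)\Delta_{23}.
\end{multline*}
The cofactor matrix of $DZ$ is divergence free. Pairing it with the derivative of the map $x\mapsto\varphi(r)x$, we obtain
\[
\int\varphi\,(\Delta_{12}+\Delta_{13})+(r\varphi)'\Delta_{23}=0
\]
for every smooth $\varphi$. We add this identity with $\varphi=\tau-\Pi$, for which $(r\varphi)'=-N-\Pi$ by \eqref{stress}. The coefficients of $\Delta_{12}+\Delta_{13}$ and of $\Delta_{23}$ become $-2g$ and $2(Q^2-A)$.

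Let $T=(G_{ab})_{a,b\in\{2,3\}}$. Using $|T|^2=2|T^\circ|^2+2\det T$, the new integrand is
\begin{multline*}
AG_{11}^2+y\,G_{11}\tr T+Q^2(\tr T)^2+g\sum_a(G_{1a}+G_{a1})^2\\
+2Q(1+P)|T^\circ|^2+V\Big(\sum_aG_{1a}^2-2\det T\Big).
\end{multline*}
We have $rG_{11}=\dot\alpha$, $rG_{a1}=\dot\xi_a$, $rG_{1a}=\nabla_a\alpha-\xi_a$ and $rT=\nabla\xi+\alpha I$. Finally, by \eqref{bochner},
\[
\int_{\S^2}|\nabla\alpha-\xi|^2-2\det(\nabla\xi+\alpha I)=\int_{\S^2}|\nabla\alpha|^2-2\alpha^2 .
\]
This proves \eqref{formula}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gap}]
First let $Z\in C_c^\infty(\R^3\setminus\{0\};\R^3)$. Expand $\alpha=\sum\alpha_YY$ and $\xi=\sum\beta_Y\nabla Y+\xi^\perp$. Then $\gamma=\sum\gamma_YY$ with $\gamma_Y=\alpha_Y-\frac\Lambda2\beta_Y$. Formula \eqref{formula} splits as $S=S^\perp+\sum_YS_Y$, where
\[
S^\perp=\int_0^\infty\!\!\int_{\S^2}g\,|\dot\xi^\perp-\xi^\perp|^2+2Q(1+P)|(\nabla\xi^\perp)^\circ|^2\ \ge0 .
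\]
We treat each $S_Y$ separately and drop the index $Y$ from $\alpha,\beta,\gamma$. By \eqref{korn}, for $\ell\ge1$,
\begin{multline}\label{block}
S_Y=\int_0^\infty\Big\{A\dot\alpha^2+2y\dot\alpha\gamma+4Q^2\gamma^2+\Lambda g(\dot\beta-\beta+\alpha)^2\\
+(\Lambda-2)V\alpha^2+\frac{4(\Lambda-2)}\Lambda Q(1+P)(\alpha-\gamma)^2\Big\}\,dr .
\end{multline}

\smallskip
\emph{Step 1: $\ell=0$.} Here $\gamma=\alpha$, and the integrand is $A\dot\alpha^2+2y\dot\alpha\alpha+(4Q^2-2V)\alpha^2$. We add the total derivative $-2(r\tau\alpha^2)'=2(N+\mu)\alpha^2-4\tau\alpha\dot\alpha$ and use $\mu\geq0$. This gives
\[
S_Y\ge\int_0^\infty A\dot\alpha^2-4(P+PQ-Q)\dot\alpha\alpha+2(2P+PQ-Q)\alpha^2\,dr .
\]
The integrand is positive definite, because $P>Q$ and
\[
A(2P+PQ-Q)-2(P+PQ-Q)^2=Q(P^2+2PQ+3P-2Q)>0 .
\]

\smallskip
\emph{Step 2: $\ell\ge2$.} Now $\Lambda\ge6$, and $V>0$ by \eqref{three}. The second line of \eqref{block} is thus at least $4V\alpha^2+\frac83Q(1+P)(\alpha-\gamma)^2$. We drop the term containing $g$ and add
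\[
-\tfrac12(r\tau\alpha^2)'=\tfrac12(N+\mu)\alpha^2-\tau\alpha\dot\alpha .
\]
With $x=\dot\alpha$ and $\eta=\gamma-\alpha$ we obtain $S_Y\ge\int_0^\infty Q\,H\,dr$, where
\begin{multline*}
H=(K+2P)x^2+4(P-1-Q)x\gamma-(K+2P-2-Q)x\alpha\\
+4Q\gamma^2+\big(\tfrac{11}2K+5P-\tfrac{11}2Q-5\big)\alpha^2+\tfrac83(1+P)\eta^2 .
\end{multline*}
The form $H$ is an affine function of $(K,P,Q)$, which we now regard as independent variables. By \eqref{three}, and since $K(1+2Q)=K+2P$, this triple lies in the polyhedron
\[
\{K\ge1,\quad0\le Q\le P,\quad K+2P\ge3\}.
\]
The polyhedron has three vertices and three extreme directions. The values of $H$ at the vertices, and of its linear part in these directions, are
\[
\begin{array}{lll}
\text{vertex}&(3,0,0):&3x^2-5x\alpha-4x\eta+\frac{23}2\alpha^2+\frac83\eta^2,\\[3pt]
\text{vertex}&(1,1,0):&3x^2-x\alpha+\frac{11}2\alpha^2+\frac{16}3\eta^2,\\[3pt]
\text{vertex}&(1,1,1):&3x^2-4x\gamma+4\gamma^2+\frac{16}3\eta^2,\\[3pt]
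\text{direction}&(1,0,0):&x^2-x\alpha+\frac{11}2\alpha^2,\\[3pt]
\text{direction}&(0,1,0):&2x^2+2x\alpha+4x\eta+5\alpha^2+\frac83\eta^2,\\[3pt]
\text{direction}&(0,1,1):&2x^2-x\alpha-\frac12\alpha^2+4\gamma^2+\frac83\eta^2 .
\end{array}
\]
The first three forms are positive definite, and the last three are nonnegative. For the first use $\frac{25}{46}+\frac32<3$. For the fifth use $\frac15+\frac32<2$. For the sixth use $4\gamma^2+\frac83\eta^2\ge\frac85\alpha^2$. The others are immediate. Hence $H$ is positive definite in $(\dot\alpha,\alpha,\gamma)$ for every $r>0$.

\smallskip
\emph{Step 3: $\ell=1$.} Here $\gamma=\alpha-\beta$, and the integrand in \eqref{block} is
\[
A\dot\alpha^2+2y\dot\alpha\gamma+4Q^2\gamma^2+2g(\dot\beta+\gamma)^2 .
\]
Since $h>0$, we may define
\[
\zeta=\frac{K-1}h>0,\qquad z=y-2g\zeta .
\]
Adding $-2(rg\zeta\gamma^2)'$ and completing the squares, we find
\begin{equation}\label{squares}
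S_Y=\int_0^\infty\frac{(A\dot\alpha+z\gamma)^2}A+2g\big(\dot\beta+(1+\zeta)\gamma\big)^2+\mathcal R\gamma^2\,dr,
\end{equation}
where
\[
\mathcal R=4Q^2-\frac{z^2}A-2g\zeta(\zeta+3)-2\dot g\zeta-2g\dot\zeta .
\]
We now compute $\mathcal R$. The definitions give $hz=-2P-2cpq(1+Q-P)$, so by \eqref{sys}
\begin{equation}\label{pdot}
\frac{\dot p}p=\frac{hz}A-\frac\mu{2A},\qquad\frac{\dot k}k=h+\frac{\dot p}p .
\end{equation}
Differentiate $h\zeta=K-1$, using $\dot h=s^2K+c\dot k$ and the identities
\[
s^2K=h(\zeta+2-h),\qquad k(2k-c\zeta)=K+1+\zeta .
\]
The result is
\[
\dot\zeta=2K-\zeta-\zeta^2+(K+1+\zeta)\Big(\frac zA-\frac\mu{2Ah}\Big).
\]
We also have $-2\dot g\zeta=4(1+2Q)(P-Q)$, $gK=P(1+Q)$ and $z+2g(K+1+\zeta)=2A$. Therefore
\[
\mathcal R=\big[4Q^2+4(1+2Q)(P-Q)-4P(1+Q)-4g\zeta-2z\big]+\frac{g(K+1+\zeta)}{Ah}\,\mu .
\]
The bracket equals $4Q(P-1-Q)-2y=0$. So $\mathcal R\equiv0$ if $m=0$, and $\mathcal R>0$ if $m>0$.

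\smallskip
\emph{Step 4: the null space.} Tangent fields in $C_c^\infty(\R^3\setminus\{0\})$ are dense among all tangent fields in $X$. Indeed, a point has zero capacity, and the projection $v\mapsto v-\<U,v\>U$ is bounded on $X$. The form $S$ is continuous on $X$, and convergence of $v$ in $X$ implies convergence of $Z$ in $H^1_{\rm loc}(\R^3\setminus\{0\})$. By Fatou's lemma, for every tangent $v\in X$ the number $S(v)$ is at least the sum of $S^\perp$ and the nonnegative integrals found in Steps 1--3. In particular $S\geq0$.

Suppose $S(v)=0$. Then $(\nabla\xi^\perp)^\circ=0$ and $\dot\xi^\perp=\xi^\perp$, so $\xi^\perp$ is an infinitesimal rotation of $\R^3$. By Steps 1 and 2, all components with $\ell\ne1$ vanish. For $\ell=1$, \eqref{squares} gives
\begin{equation}\label{first}
A\dot\alpha+z\gamma=0,\qquad\dot\beta+(1+\zeta)\gamma=0,\qquad\mathcal R\gamma=0 .
\end{equation}
If $m>0$, then $\gamma=0$ and $\alpha=\beta$ is constant.

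If $m=0$, the solutions $(\alpha,\beta)$ of \eqref{first} are spanned by $(1,1)$ and $(-1/p,\,c/q)$. For the second pair, note that $\gamma=-h/p$ and $\dot\beta=(k+c)/q$, and use \eqref{pdot}. Now $p\alpha$ is the $Y$-coefficient of the component of $v$ along the unit vector $(-s,c\,\theta)$. Since $v\in L^6$, it cannot have a nonzero limit as $r\to\infty$. This excludes the second pair, and again $\alpha=\beta$ is constant.

For $\ell=1$ the field $Y\theta+\nabla Y$ is a constant vector. So $Z$ is a Killing field of $\R^3$, and $v\in T_U\M$.

\smallskip
\emph{Step 5: the gap.} Suppose there are tangent $v_j\perp T_U\M$ with $\|v_j\|_X=1$ and $S(v_j)\to0$. Let $v$ be a weak limit. It is tangent and orthogonal to $T_U\M$. By Lemma~\ref{expand} and lower semicontinuity, $B(v)\le-1$ and $S(v)\le0$. The first inequality gives $v\neq0$, and the second then contradicts Step~4.
\end{proof}

Theorem~\ref{main} follows from Theorem~\ref{gap} by the argument in Appendix~\ref{appA}.

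\begin{proof}[Proof of Corollary~\ref{orbit}]
By Theorem~\ref{main}, the Sobolev inequality and the invariance of $E$, there is $\eta_0>0$ such that \eqref{stab} holds whenever $\inf_\M\|u-\phi\|_X<2\eta_0$. As long as $u(t)$ satisfies this condition, the asserted estimate follows from $\mathcal E(t)\le\mathcal E(0)$. That estimate gives $\inf_\M\|u(t)-\phi\|_X<\eta_0$. By continuity the condition holds for all $t$.
\end{proof}

\section{Hedgehogs of higher degree}\label{sec5}

\begin{proof}[Proof of Theorem~\ref{higher}]
The second variation on compactly supported tangent fields is again given by \eqref{defS}. Write $U=(c,qx)$. The function $q$ vanishes at a radius $r_1>0$ where $f=\pi$, and it tends to $0$ at infinity. It does not vanish identically on $(r_1,\infty)$. Hence there is $r_0>r_1$ with $q'(r_0)=0$ and $q(r_0)\ne0$.

For $m=0$, translations of $\R^3$ and all rotations of $\S^3$ preserve the Euler--Lagrange equation. Let $E_1=(1,0,0)$. Then $\partial_1U$ and $\chi=(-qx_1,\,cE_1)$ are Jacobi fields, and so is
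\[
J=c(r_0)\,\partial_1U-q(r_0)\,\chi .
\]
On the sphere $|x|=r_0$ we have $\partial_1U=(c'\theta_1,qE_1)$. Differentiating $c^2+r^2q^2=1$ gives $cc'+rq^2=0$ there. Thus $J=0$ on this sphere. On the plane $x_1=0$ we have $J\to(0,-q(r_0)E_1)$ at infinity, so $J\not\equiv0$.

Let $v=J$ in $B_{r_0}$ and $v=0$ outside. Testing the Jacobi equation with $v$ gives $S(v)=0$. If $S$ were nonnegative, then $v$ would be a weak solution of the Jacobi equation on $\R^3$. This system is strongly elliptic, because $\Omega(v)$ vanishes when $\nabla v$ has rank one. Its coefficients are analytic away from the origin, because $f$ solves \eqref{ode}. Solutions of such systems are analytic \cite{MN}, so $v$ and $J$ are analytic on $\R^3\setminus\{0\}$. Then $v\equiv0$ and hence $J\equiv0$, a contradiction.
\end{proof}

\appendix

\section{Proof of Theorem \ref{main}}\label{appA}

Maps in $\mathcal A$ need not have $\nabla u\in L^4$, so the quartic term cannot be treated as a Taylor remainder. Following the idea of \cite{FZ} and \cite[Appendix A]{WZ}, we keep it inside a nonnegative term and use lower semicontinuity.

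Suppose the theorem fails. Then there are $u_j\in\mathcal A$ with $u_j\to U$ in $L^2_{\rm loc}$ and
\begin{equation}\label{fail}
E(u_j)-E(U)<\tfrac1j\inf_{\phi\in\M}d(u_j,\phi)^2 .
\end{equation}
Since $d(u_j,U)^2\le2E(u_j)+2E(U)$, we get $\limsup E(u_j)\le E(U)$. Hence $u_j-U\rightharpoonup0$ in $X$. Lemma~\ref{expand} gives $B(u_j-U)\to0$, and then $d(u_j,U)\to0$.

For $\phi=RU(\cdot-a)$ and $|a|\to\infty$, the number $\|u_j-\phi\|_X^2$ tends to $\|u_j-e\|_X^2+\|U-e\|_X^2$. So for large $j$ the infimum of $\|u_j-\phi\|_X$ over $\M$ is attained. After translating and rotating $u_j$, which preserves \eqref{fail}, we may assume it is attained at $U$. Then $v_j=u_j-U$ is $X$-orthogonal to $T_U\M$, and $\|v_j\|_X\to0$.

Put $\varepsilon_j=d(u_j,U)$. By \eqref{exact} and \eqref{fail},
\[
B(v_j)<-(1-\tfrac1j)\varepsilon_j^2 .
\]
In particular $\varepsilon_j>0$, and $\varepsilon_j\le C\|v_j\|_X\to0$. Define
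\[
w_j=\frac{v_j}{\varepsilon_j},\qquad\Theta_j=\frac{\Omega(u_j)-\Omega(U)}{\varepsilon_j}=Lw_j+\varepsilon_j\Omega(w_j).
\]
Then $\|w_j\|_X^2+\|\Theta_j\|_{L^2}^2=1$. Passing to a subsequence, $w_j\rightharpoonup w$ in $X$, with $w\perp T_U\M$. The field $w$ is tangent, because $\<U,w_j\>=-\frac12\varepsilon_j|w_j|^2\to0$ in $L^3$.

Since $\varepsilon_j\Omega(w_j)\to0$ in $L^1$ and $\Theta_j$ is bounded in $L^2$, we have $\Theta_j\rightharpoonup Lw$ in $L^2$. Therefore
\[
\|w\|_X^2+\|Lw\|_{L^2}^2\le1,\qquad B(w)=\lim B(w_j)\le-1 .
\]
So $w\ne0$ and $S(w)\le0$. This contradicts Theorem~\ref{gap}.\qed

\section{Existence of the profile}\label{appB}

\begin{proposition}
For every $m\ge0$ there is a Skyrmion.
\end{proposition}

\begin{proof}
We shoot from the origin with slope $f'(0)=-a<0$.

\emph{Local solutions.} Put $p=a\tilde p$, $q=a\tilde q$, $\rho=a^2r^2$ and $\epsilon=a^{-2}$. Near the origin $c=-(1-\rho\tilde q^2)^{1/2}$, and \eqref{sys} becomes
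\[
2\rho\,\partial_\rho\tilde q=-c\tilde p-\tilde q,\qquad
2\rho\,\partial_\rho\tilde p=\frac{-2\epsilon\tilde p-2c\tilde q(\epsilon+\tilde q^2-\tilde p^2)-m^2\epsilon^2\rho\tilde q}{\epsilon+2\tilde q^2}.
\]
For every $\epsilon\ge0$ the right sides vanish at $(\tilde p,\tilde q,\rho)=(1,1,0)$. Their Jacobian in $(\tilde p,\tilde q)$ at this point has the eigenvalues $0$ and $-3$, neither of which is a positive even integer. By the Briot--Bouquet theorem there is a unique solution that is analytic in $\rho$ and has the value $(1,1)$ at $\rho=0$. It depends continuously on $\epsilon\geq0$. This gives a solution $f=f_a$ of \eqref{ode} for which $(c,qx)$ is smooth at $x=0$.

Let $[0,r_a)$ be the maximal interval on which $f>0$ and $f'<0$. By \eqref{stress}, the function $\Gamma=r^2\tau$ satisfies
\begin{equation}\label{Gamma}
\Gamma'=2r(Q^2-P)-2m^2r^2sp\le2r^{-3},\qquad(rp)^2(1+2Q)=\Gamma+s^2(2+Q).
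\end{equation}
So $p$ stays bounded on bounded intervals. If $r_a<\infty$, the solution therefore extends beyond $r_a$. By uniqueness for \eqref{ode}, either $f(r_a)=0>f'(r_a)$ or $f(r_a)>0=f'(r_a)$.

Let $\mathcal O$ be the set of $a$ for which the first alternative occurs. It is open. For $a\in\mathcal O$ we have $k\to\infty$ as $r\to r_a$, so Proposition~\ref{general} gives $k>1$ and $\kappa>3$. Letting $r\to0$, we get $a\ge1$.

\emph{Large $a$ belong to $\mathcal O$.} In this step the constants are independent of $a$. Fix $\rho_1>0$ so small that $\tilde p,\tilde q\in[0.9,1.1]$ on $[0,\rho_1]$ for all large $a$. At $r_1=\sqrt{\rho_1}/a$ we then have $2c_1a^2\le\Gamma(r_1)\le Ca^2$ with $c_1>0$. For $r\ge r_1$ we have $Q\le r_1^{-2}$, so \eqref{Gamma} gives $\Gamma\le Ca^2$ and $rp\le Ca$.

As long as $\Gamma\ge c_1a^2$, \eqref{Gamma} also gives $rp\ge c_2>0$. Since $f$ can decrease by at most $\pi$, this forces $r\le r_1e^{\pi/c_2}\le1$. Then $\Gamma'\ge-2(Ca+m^2)p$, so $\Gamma$ decreases by at most $2\pi(Ca+m^2)<c_1a^2$. Hence $\Gamma\ge c_1a^2$ and $rp\ge c_2$ hold up to $r_a$, and $a\in\mathcal O$.

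\emph{Conclusion.} Let $a=\inf\mathcal O\ge1$. Then $a\notin\mathcal O$. By continuous dependence, $f_a$ satisfies $k\ge1$ on $(0,r_a)$. This excludes the second alternative, so $r_a=\infty$. Finally $r(\log\tan\frac f2)'=-k\le-1$ gives $f(\infty)=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} G. S. Adkins and C. R. Nappi, \emph{The Skyrme model with pion masses}, Nuclear Phys. B 233 (1984), 109--115.

\bibitem{BE} G. Bianchi and H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991), 18--24.

\bibitem{CDSS} M. Creek, R. Donninger, W. Schlag and S. Snelson, \emph{Linear stability of the Skyrmion}, Int. Math. Res. Not. IMRN (2017), 2497--2537.

\bibitem{Es} M. J. Esteban, \emph{A direct variational approach to Skyrme's model for meson fields}, Comm. Math. Phys. 105 (1986), 571--591.

\bibitem{FZ} A. Figalli and Y. R.-Y. Zhang, \emph{Sharp gradient stability for the Sobolev inequality}, Duke Math. J. 171 (2022), 2407--2459.

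\bibitem{KL} L. V. Kapitanskii and O. A. Ladyzhenskaya, \emph{On Coleman's principle concerning stationary points of invariant functionals}, Zap. Nauchn. Sem. LOMI 127 (1983), 84--102.

\bibitem{Li} D. Li, \emph{Global well-posedness of hedgehog solutions for the $(3+1)$ Skyrme model}, Duke Math. J. 170 (2021), 1377--1418.

\bibitem{LY} F. Lin and Y. Yang, \emph{Existence of energy minimizers as stable knotted solitons in the Faddeev model}, Comm. Math. Phys. 249 (2004), 273--303.

\bibitem{Lo} M. Loss, \emph{The Skyrme model on Riemannian manifolds}, Lett. Math. Phys. 14 (1987), 149--156.

\bibitem{Ma} N. S. Manton, \emph{Geometry of Skyrmions}, Comm. Math. Phys. 111 (1987), 469--478.

\bibitem{MS} N. Manton and P. Sutcliffe, \emph{Topological Solitons}, Cambridge University Press, 2004.

\bibitem{MK} M. P. Mattis and M. Karliner, \emph{Baryon spectrum of the Skyrme model}, Phys. Rev. D 31 (1985), 2833--2848.

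\bibitem{MT} J. B. McLeod and W. C. Troy, \emph{The Skyrme model for nucleons under spherical symmetry}, Proc. Roy. Soc. Edinburgh Sect. A 118 (1991), 271--288.

\bibitem{Mi} P. Mironescu, \emph{On the stability of radial solutions of the Ginzburg--Landau equation}, J. Funct. Anal. 130 (1995), 334--344.

\bibitem{MN} C. B. Morrey and L. Nirenberg, \emph{On the analyticity of the solutions of linear elliptic systems of partial differential equations}, Comm. Pure Appl. Math. 10 (1957), 271--290.

\bibitem{Si} J. Sivaloganathan, \emph{The generalised Hamilton--Jacobi inequality and the stability of equilibria in nonlinear elasticity}, Arch. Rational Mech. Anal. 107 (1989), 347--369.

\bibitem{Sk} T. H. R. Skyrme, \emph{A non-linear field theory}, Proc. Roy. Soc. London Ser. A 260 (1961), 127--138.

\bibitem{WZ} G. Wang and M. Zhang, \emph{Stability of spinorial Sobolev inequalities on $\S^n$}, arXiv preprint, August 2025.

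\bibitem{WZ2} G. Wang and M. Zhang, \emph{The sharp curl-Sobolev inequality}, arXiv:2607.23827.

\end{thebibliography}

\end{document}
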